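# Logarithmic Sobolev inequalities and cutoff for lattice spin systems without strong spatial mixing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a translation-invariant spin system on $\mathbb Z^d$ with finitely many spin values and a bounded finite-range interaction. We prove that the logarithmic Sobolev inequality is equivalent to rapid mixing of Glauber dynamics, and that it can be certified on a single torus. On tori of side $N$, the mixing time is therefore either of order $\log N$, with cutoff, or at least of order $N$. The first alternative holds under the Dobrushin–Shlosman uniqueness condition, for weakly mixing attractive systems, and throughout the weakly mixing high-temperature phase of any model. In every dimension, this covers the Potts model for all $\beta<\beta_c$ and the Ising model in any nonzero field. For real spins with summable interactions, we prove a converse of the Otto–Villani theorem.

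## 1. Introduction

Marton [1] proved that a contractivity condition of Dobrushin–Shlosman type implies Talagrand's transport inequality, and hence measure concentration. She asked whether conditions of this kind, or the transport inequality itself, imply a logarithmic Sobolev inequality (LSI).

The underlying problem is to decide which lattice Gibbs measures satisfy an LSI. The classical theory solves it when the inequality is required under all boundary conditions. In dimension $d\ge3$ that requirement is too strong, because a boundary layer can undergo a phase transition while the bulk does not. We give a characterization that involves only the bulk.

### Setting

Let $S$ be a finite set with $|S|\ge2$, and let $d,r\ge1$. An *interaction* is a function $h:S^{\{0,\dots,r\}^d}\to\mathbb R$, and $h_x$ is its translate by $x$. The Hamiltonian is $\sum_xh_x$. On the torus $\mathbb T_N=(\mathbb Z/N\mathbb Z)^d$, $N>2r$, its Gibbs measure is denoted by $\mu_N$.

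Distances are in the sup norm, and $A^k=\{x:\operatorname{dist}(x,A)\le k\}$. We write $\|\cdot\|_\Lambda$ for the total variation distance between marginals on $\Lambda$. For finite $A$, the kernel $E_A$ resamples the spins in $A$ from the Gibbs distribution given the other spins.

Glauber dynamics $P_t$ has generator $\sum_x(E_x-I)$. Its worst-case mixing time on $\mathbb T_N$ is $t_N(\varepsilon)$, and $t_N=t_N(1/4)$. A Gibbs measure $\mu$ satisfies an LSI with constant $C$ if
$$\operatorname{Ent}_\mu(f^2)\le C\sum_x\mu\big[(f-E_xf)^2\big]\qquad\text{for all local }f.$$
The interaction is *weakly mixing* if there are $C,c>0$ such that
$$\big\|E_{\{0\}^k}(\eta,\cdot)-E_{\{0\}^k}(\eta',\cdot)\big\|_{\{0,\dots,r\}^d}\le Ce^{-ck}\qquad\text{for all }k\ge r,\ \eta,\eta'. \tag{WM}$$

### Results

**Theorem 1.** There are $c_0>0$ and $N_0$, depending only on $d$ and $r$, such that the following are equivalent.

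- **(a)** $t_N\le c_0N$ for at least one $N\ge N_0$.
- **(b)** On $\mathbb Z^d$ there are a Gibbs measure $\mu$ and $C,c>0$ with $\|\delta_\eta P_t-\mu\|_\Lambda\le C|\Lambda|e^{-ct}$ for all $\eta$, all $t$ and all cubes $\Lambda$.
- **(c)** Some Gibbs measure on $\mathbb Z^d$ satisfies an LSI.
- **(d)** The measures $\mu_N$ satisfy an LSI with a constant independent of $N$.
- **(e)** $t_N=\Theta(\log N)$, and there is cutoff: $t_N(\varepsilon)-t_N(1-\varepsilon)=O_\varepsilon(\log\log N)$ for every $\varepsilon\in(0,1/2)$.

Call $h$ *regular* if these conditions hold.

**Theorem 2.** The interaction $h$ is regular in each of the following cases.

- **(i)** There are a finite set $V\ni0$ and $\delta>0$ such that, whenever $\eta,\eta'\in S^{\mathbb Z^d}$ differ at one site,
$$\sum_xW_1\big(E_{x+V}(\eta,\cdot)|_{x+V},\,E_{x+V}(\eta',\cdot)|_{x+V}\big)\le(1-\delta)|V|.$$
Here $W_1$ is the transport distance for the Hamming metric.
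- **(ii)** $S=\{\pm1\}$, and $h$ is attractive and weakly mixing.
- **(iii)** There is a $C^1$ path of interactions $(h^s)_{0\le s\le1}$ from $0$ to $h$ along which (WM) holds with uniform constants.

Conversely, (WM) holds uniformly on every compact set of regular interactions.

Condition (i) is the Dobrushin–Shlosman *uniqueness* condition. It is the finite-spin form of Marton's condition [1, (1.3)], imposed only on whole translates of one patch. By (iii) and the converse, as the temperature of any model is lowered, the LSI and uniform weak mixing first fail at the same point.

**Corollary 3.**

1. For every interaction, either (e) holds or $t_N>c_0N$ for all $N\ge N_0$.
2. The regular interactions form an open set.
3. For all $d,q\ge2$, the ferromagnetic $q$-state Potts model is regular for every $\beta<\beta_c(q,d)$.
4. In every dimension, the ferromagnetic Ising model in a nonzero field is regular at every positive temperature.

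Our last result concerns Marton's own class of examples [1, (1.10)]. We write $D(\cdot\|\cdot)$ for relative entropy.

**Theorem 4.** Let $\Lambda\subset\mathbb Z^d$ be finite, and let
$$\mu(dx)\propto\exp\Big(-\sum_{i\in\Lambda}(U_i+K_i)(x_i)-\tfrac12\langle x,Bx\rangle\Big)dx\quad\text{on }\mathbb R^\Lambda .$$
Assume that $U_i\in C^2$, $U_i''\ge\lambda$ and $\operatorname{osc}K_i\le M$. Assume that $B$ is symmetric, that $\lambda I+B\succeq\gamma I$ with $\gamma>0$, and that $|B_{ij}|\le J(i-j)$ for a summable $J$. If $W_2(\nu,\mu)^2\le\frac2\rho D(\nu\|\mu)$ for all $\nu$, then
$$D(\nu\|\mu)\le\frac{e^{ML^d}}{\gamma}\int\Big|\nabla\log\frac{d\nu}{d\mu}\Big|^2d\nu ,$$
where $L$ is any positive integer with $\sum_zJ(z)\min(1,|z|_1/L)\le\rho/4$.

The constant does not depend on $\Lambda$, and the interaction need not be small. If the single-site potential has second derivative tending to infinity, as in the $\varphi^4$ model, then $\lambda$ can be made arbitrarily large by increasing $M$. The condition on $\lambda I+B$ is then automatic. Within this class, the transport inequalities of [1] all yield LSIs, with no need for exponential decay of $J$.

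### Previous results

An LSI uniform in boundary conditions is equivalent to strong spatial mixing, by work of Stroock–Zegarlinski and Martinelli–Olivieri [2, 4]; see also [5, 6, 7]. The route from contractive couplings to entropy factorization in [8] requires contraction under all pinnings. For general Markov chains, contraction does not imply even a modified LSI with a comparable constant [9].

The implication (c)⇒(b) is due to Stroock and Zegarlinski [3]. Exponential convergence to equilibrium was known under (i) [10] and under (ii) [4]. We obtain the LSI and cutoff under these hypotheses.

For the Potts model with $d,q\ge3$ and all $\beta<\beta_c$, Blanca, Gheissari, Park and Zhang [11] proved $t_N\le N^{d+o(1)}$ in our normalization, and stated $O(\log N)$ as the expected answer. Yin and Khemani [12] proved a uniform spectral gap under a path hypothesis of type (iii), which gives $t_N=O(N^d)$. Chen, Ding and Lu [13] transport LSIs along temperature paths under local mixing and local energy hypotheses, which they verify for quantum systems in one dimension and at high temperature.

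Lubetzky and Sly [14] proved cutoff for the Ising model under strong spatial mixing and for $\beta<\beta_c$, and for non-monotone models at sufficiently high temperature. Sly and Yang [15] found the cutoff location and a bounded window for the Potts model at sufficiently high temperature.

For real spins, an LSI implies the transport inequality [16], and the converse is false in general [17]. LSIs under smallness conditions on the interaction were proved in [18].

### Method

The usual proofs resample a box, which exposes them to phase transitions on its boundary. We replace resampling by an *eraser*: a measure-preserving kernel that forgets a box and moves information only a short distance. Section 3 shows that one good eraser implies the LSI. Sections 4 and 5 construct erasers.

## 2. Preliminaries

A *gate on* a finite set $U$ is a Markov kernel $K$ that changes only spins in $U$, reads only spins in $U^r$, and satisfies $E_UK=E_U$. Gates preserve every Gibbs measure. A gate on $U$ is also a gate on any larger set, and gates on sets at distance greater than $r$ commute.

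### Entropy

On the torus, put $\mu=\mu_N$, $D(\nu)=D(\nu\|\mu)$, and
$$D_A(\nu)=D(\nu\|\nu E_A)=D(\nu)-D(\nu_{A^c}\|\mu_{A^c})=D(\nu)-D(\nu E_A).$$
This quantity increases with $A$. We use four facts.

- **(F1)** If $K$ is a gate on $U$, then $D(\nu)-D(\nu K)\le D_U(\nu)$ and $D_U(\nu K)\le D_U(\nu)$. Indeed, $K$ fixes the marginal off $U$ and does not increase $D$.
- **(F2)** If the sets $A_i$ are at mutual distance greater than $r$, then $D_{\cup A_i}\le\sum_iD_{A_i}$. This is tensorization for the conditional product measure.
- **(F3)** $D_A\le C_{|A|}\sum_{x\in A}D_x$. This follows from tensorization for the uniform measure and the Holley–Stroock perturbation lemma.
- **(F4)** If any two rows of a kernel $F$ are within total variation distance $\varepsilon$, then $D(\pi F\|\pi'F)\le\varepsilon D(\pi\|\pi')$ for all $\pi,\pi'$ [19].

Single-site conditional probabilities are bounded below. Hence $D_x(f\mu)$ is comparable to $\mu[(\sqrt f-E_x\sqrt f)^2]$, and (d) is equivalent to
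$$D(\nu)\le C\sum_xD_x(\nu)\qquad\text{for all }N\text{ and }\nu. \tag{1}$$
By Jensen's inequality, Glauber dynamics satisfies
$$-\frac d{dt}D(\nu P_t)\ge\sum_xD_x(\nu P_t). \tag{2}$$

### Finite speed of propagation

For a finite set $V\ni0$, the *$V$-dynamics* applies $E_{y+V}$ at the rings of a rate-one Poisson clock at each site $y$. Glauber dynamics is the case $V=\{0\}$. Every Gibbs measure is reversible for these dynamics.

The *history* of $x$ at time $t$ starts as $\{x\}$. Going backwards in time, we add $(y+V)^r$ at each ring whose block $y+V$ meets the current set. There is $v=v(d,r,V)$ such that
$$\mathbb P\big(\text{the history of }x\text{ leaves }\{x\}^k\big)\le e^{-k/v}\qquad\text{for }k\ge vt. \tag{3}$$
Indeed, leaving requires a time-ordered chain of $j\ge k/(r+\operatorname{diam}V)$ neighbouring rings, and the expected number of chains of length $j$ is at most $(Ct)^j/j!$.

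The spin at $x$ at time $t$ is determined by the initial spins and the updates in its history. Suppressing updates can only shrink histories.

## 3. One eraser implies the LSI

**Definition.** An *$(A,n,\varepsilon)$-eraser* is a gate $K$ on $A^n$ with the following property. If $\eta$ and $\eta'$ have disagreement set $\Delta$, then $K(\eta,\cdot)$ and $K(\eta',\cdot)$ can be coupled so that, with probability at least $1-\varepsilon$, the outputs disagree only inside $\Delta^n\setminus A$.

Fix the constants
$$\chi=15^d,\qquad\kappa=4\chi,\qquad\varepsilon_0=\tfrac12(27\chi)^{-d}.$$
Our finite-size condition is:

> **(E)** For some $n\ge r$ there is a $(Q,n,\varepsilon_0)$-eraser, where $Q$ is a cube of side $\kappa n$.

Such a gate sees only $Q^{n+r}$. It can therefore be translated, and moved between $\mathbb Z^d$ and any torus whose side is at least twice that of $Q^{n+r}$.

**Proposition 5.** Under (E), for all $1\le R\le N$ and all $\nu$,
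$$\sum_{x\in\mathbb T_N}D_{x+[0,R)^d}(\nu)\le CR^d\sum_{x\in\mathbb T_N}D_x(\nu). \tag{4}$$
The constant depends only on $d,r,n,|S|$ and a bound on $\|h\|_\infty$. The case $R=N$ is (1).

We first amplify the eraser. Put $\ell=\chi n$.

**Lemma 6.** Assume (E). Let $m\ge1$, $w=12\chi\ell m$, $N\ge2w$ and $A\subset\mathbb T_N$. There is a $\mu$-preserving kernel $K$ with the following properties.

1. Inputs with disagreement set $\Delta$ can be coupled so that, with probability at least $1-|A|2^{-m}$, the outputs disagree only inside $\Delta^w\setminus A$.
2. $D_W(\nu K)\le D_{W^w}(\nu)$ for all $W$ and $\nu$.
3. There is a list of at most $m|A^w|$ cubes $C_i$ of side $2w$ such that $D(\nu)-D(\nu K)\le\sum_iD_{C_i}(\nu)$ for all $\nu$.

*Proof.* Tile the torus by boxes with sides in $[\ell,2\ell]$. For each tile $T$, choose a cube $Q_T$ of side $4\ell=\kappa n$ with $T^\ell\subset Q_T\subset T^{2\ell}$. Its eraser is a gate on $U_T=Q_T^n\subset T^{3\ell}$, a cube of side at most $5\ell$.

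At most $\chi$ tiles lie within distance $7\ell$ of a given tile, counting the tile itself. So we can colour the tiles with $\chi$ colours in such a way that tiles of the same colour are more than $7\ell$ apart. Their sets $U_T$ are then more than $r$ apart.

Keep only the tiles for which $U_T$ meets $A^{w/2}$. They lie in $A^w$, so there are at most $|A^w|$ of them. A *layer* applies the erasers of all kept tiles of one colour. A *round* applies the $\chi$ layers in order. Let $K$ consist of $m$ rounds.

*Property 1.* Couple the two copies layer by layer. At each gate use the eraser coupling, taking identical outputs if the inputs agree on $U_T^r$. Say that the gate *fails* if its exceptional event occurs. Given the earlier layers, this has probability at most $\varepsilon_0$.

Every disagreement $y$ after a layer has a parent disagreement before that layer:

- If $y$ lies in no set $U_T$ of the layer, the parent is $y$.
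- If $y\in U_T$ and the gate succeeds, then $y\notin Q_T$ and there is a parent within distance $n$.
- If $y\in U_T$ and the gate fails, there is a parent in $U_T^r$, hence within distance $6\ell$.

A lineage therefore moves at most $6\ell\chi m=w/2$ in total. In particular, the final disagreements lie in $\Delta^w$.

Consider a lineage ending at $x\in A$. It stays in $A^{w/2}$, so every tile $T$ with $U_T$ meeting it was kept. We claim that it passes through a failed gate in every round. Suppose that in some round it does not, and let $T$ be the tile in which it starts that round. It moves at most $\chi n=\ell$ during the round, so it lies in $Q_T$ just after the layer of $T$. This is impossible when that gate succeeds.

Choose one such failed tile in each round. Consecutive choices are within distance $13\chi\ell$ of each other, and the last is within that distance of $x$. There are at most $(27\chi)^{dm}$ such sequences of tiles. Each fails in all $m$ rounds with probability at most $\varepsilon_0^m$. Thus $x$ is a disagreement with probability at most $2^{-m}$.

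*Property 2.* Write a layer as $J_1J_2$, where $J_1$ consists of the gates within distance $r$ of $W$. Then $J_1$ is a gate on $W^{6\ell}$, and $J_2$ commutes with $E_W$. By data processing and (F1),
$$D_W(\nu J_1J_2)=D(\nu J_1J_2\,\|\,\nu J_1E_WJ_2)\le D_W(\nu J_1)\le D_{W^{6\ell}}(\nu).$$
Iterating gives $D_W(\nu K')\le D_{W^{w/2}}(\nu)$ for every initial sequence of layers $K'$.

*Property 3.* By (F1) and (F2), a layer applied to $\nu K'$ decreases $D$ by at most $\sum_TD_{U_T}(\nu K')$, summed over its tiles. By the previous paragraph, each term is at most $D_{U_T^{w/2}}(\nu)$. Finally, $U_T^{w/2}$ lies in a cube of side $2w$. ∎

*Proof of Proposition 5.* As in [4, 5], we use a recursion over scales. Fix $\nu$ and put
$$\alpha(R)=R^{-d}\sum_xD_{x+[0,R)^d}(\nu).$$
Let $R_0=R_0(d,r,n)$ be large, and let $B$ be a cube of side $R$, where $R_0\le R\le N$. Put
$$m=\lceil(d+1)\log_2(2R)\rceil,\qquad w=12\chi\ell m,\qquad L=\lceil\sqrt R\rceil .$$

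The cube $B^w$ has side $R'=\min(N,R+2w)\le2R$. Label its coordinates $0,\dots,R'-1$ in each direction. Let $A$ consist of its sites with some coordinate congruent to one of $0,\dots,r-1$ modulo $L$. Then $|A|=O(R^{d-1/2})$ and $|A|2^{-m}\le1/R$. The set $B^w\setminus A$ is a union of at most $\lceil R'/L\rceil^d$ boxes $B_j$. They have sides at most $L$ and mutual distance greater than $r$.

Take $K$ from Lemma 6 and put $F=KE_{B^w\setminus A}$. If $\eta$ and $\eta'$ agree off $B$, property 1 shows that $F(\eta,\cdot)$ and $F(\eta',\cdot)$ are within total variation distance $1/R$.

Consider the pair (input off $B$, output of $F$), with input law $\nu$ or $\mu$. Apply the chain rule to this pair, and then (F4) conditionally on its first component. Since $\mu F=\mu$,
$$D(\nu F)\le D(\nu_{B^c}\|\mu_{B^c})+R^{-1}D_B(\nu).$$
Rearranging, and using (F2) with properties 2 and 3, we get
$$
\begin{aligned}
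(1-R^{-1})D_B(\nu)&\le D(\nu)-D(\nu F)\\
&=D(\nu)-D(\nu K)+D_{B^w\setminus A}(\nu K)\\
&\le\sum_iD_{C_i}(\nu)+\sum_jD_{B_j^w}(\nu).
\end{aligned}
$$

Sum this inequality over all translates of the construction and divide by $R^d$:
$$(1-R^{-1})\alpha(R)\le\frac{m|A|(2w+1)^{2d}}{R^d}\,\alpha(2w)+\frac{\lceil R'/L\rceil^d(L+2w)^d}{R^d}\,\alpha(L+2w).$$
The first coefficient is $O(R^{-1/2}\log^{2d+1}R)$, and the second is $1+O(R^{-1/2}\log R)$. For $R_0$ large enough, this gives
$$\alpha(R)\le(1+R^{-1/3})\max_{R_1\le R/2}\alpha(R_1).$$
Iterate until the scale is below $R_0$. The product of the factors is at most $\prod_{j\ge0}(1+2^{-j/3})<\infty$. Below $R_0$, (F3) gives $\alpha(R)\le C\alpha(1)$. ∎

## 4. Erasers from mixing

Put $\delta_0=\varepsilon_0/10$.

**Proposition 7.** Let $P_t$ be the $V$-dynamics, let $k\ge k_0(d,r,V)$, and let $Q$ be a cube of side $5\kappa k$. Work on $\mathbb Z^d$ or on a torus of side at least $12\kappa k$, with a Gibbs measure $\mu$. Suppose that for some $t\le k/v$,
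$$\|\delta_\eta P_t-\mu\|_{Q^{5k}}\le\delta_0\qquad\text{for all }\eta. \tag{5}$$
Then (E) holds with $n=5k$.

*Proof.* Put $W=Q^{3k}$ and $U=Q^{5k}$. Let $P^W$ be the time-$t$ kernel that performs only the updates whose blocks lie in $W$, and define $P^U$ in the same way. These are reversible gates on $W$ and $U$.

Call the clocks *bad* if the history of some $x\in U$ leaves $\{x\}^k$. By (3), we can choose $k_0\ge r$ so that this has probability at most $\delta_0$.

Let $Z$ be the kernel that sets every spin in $Q^k$ to a fixed value. The eraser will be $P^UZP^WJ$, where $J$ is a correction that restores exact invariance.

*Step 1: the dynamics repairs the reset.* We have $\mu Z=f\mu$, where $f\ge0$ depends only on the spins in $Q^{k+r}$. By reversibility, $\mu ZP^W=g\mu$, where $g=P^Wf$ depends only on the spins in $W^r$. Likewise, $\mu ZP_t=(P_tf)\mu$.

Run the full and restricted dynamics $X$ and $X^W$ from the same sample of $\mu$, with the same updates. Unless the clocks are bad, $f(X_t)=f(X^W_t)$. Given the ring times, both $X_t$ and $X_t^W$ have law $\mu$, and $\mu(f)=1$. Hence
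$$\|\mu ZP^W-\mu ZP_t\|=\tfrac12\mu|P^Wf-P_tf|\le\tfrac12\mathbb E\big[(f(X^W_t)+f(X_t))\mathbf 1_{\rm bad}\big]\le\delta_0 .$$
Since $g$ depends only on spins in $U$, hypothesis (5) now gives
$$\mu[(g-1)_+]=\|\mu ZP^W-\mu\|_U\le2\delta_0. \tag{6}$$

*Step 2: the correction.* From $\sigma$, let $J$ do nothing with probability $\min(1,1/g(\sigma))$. Otherwise, let it resample $W$ from the law proportional to $(1-g)_+\,E_W(\sigma,\cdot)$.

For every boundary condition $\xi$, the kernel $ZP^W$ maps $E_W(\xi,\cdot)$ to the probability measure $g\,E_W(\xi,\cdot)$. The kernel $J$ maps this back to $E_W(\xi,\cdot)$, because $\min(g,1)+(1-g)_+=1$. Thus $ZP^WJ$ is a gate on $W$, and $K=P^UZP^WJ$ is a gate on $U$.

*Step 3: the correction is rarely used.* Let $p(\sigma)$ be the probability that $J$ resamples when $ZP^WJ$ is started from $\sigma$. It depends only on the spins in $W^r$, and $\mu(p)\le2\delta_0$ by (6).

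By (5) and the bound on bad clocks, $\|\delta_\eta P^U-\mu\|_{W^r}\le2\delta_0$ for every $\eta$. So for every input to $K$, the correction resamples with probability at most $4\delta_0$.

*Step 4: the coupling.* Run $K$ from two inputs with the same updates. With probability at least $1-10\delta_0$, neither dynamical stage has bad clocks and neither copy is resampled by $J$. On this event, the disagreement set lies in $\Delta^k$ after $P^U$, and in $\Delta^k\setminus Q^k$ after $Z$. At the end it lies in
$$(\Delta^k\setminus Q^k)^k\subset\Delta^{2k}\setminus Q.$$
So $K$ is a $(Q,5k,\varepsilon_0)$-eraser. ∎

## 5. Erasers from a weakly mixing path

**Proposition 8.** Hypothesis (iii) of Theorem 2 implies (E).

The idea of following the path by a quasi-local evolution appears in [12]. We use such an evolution to write the Gibbs measure as a function of independent noise, and then resample part of the noise.

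*Proof.* Let $k$ be large, and work on $\mathbb T_N$ with $N=12\kappa k$. Write $\mu^s$ and $E^s_A$ for the Gibbs measure and kernels of $h^s$. All constants below are independent of $k$.

*Step 1: an evolution with marginals $\mu^s$.* Put $u_{x,r-1}=\partial_sh^s_x$. For $r\le j\le N$, put
$$u_{x,j}=E^s_{\{x\}^j}\,\partial_sh^s_x,\qquad g_{x,j}=u_{x,j-1}-u_{x,j}.$$
By (WM), the oscillation of $u_{x,j}$ decays exponentially in $j$ for $j\le N/4$. It is also nonincreasing in $j$. After changing constants, we get $|g_{x,j}|\le a_j:=Ce^{-cj}$ for all $j\le N$.

The function $g_{x,j}$ depends only on the spins in $\{x\}^{j+r}$, and $E^s_{\{x\}^j}g_{x,j}=0$. Since $\{x\}^N$ is the whole torus, telescoping gives
$$\partial_s\log\mu^s=-\sum_{x,j}g_{x,j}. \tag{7}$$

Give each pair $(x,j)$ a Poisson clock of rate $2a_j$ on $[0,1]$. At a ring at time $s$, apply the kernel $G=G^s_{x,j}$ that performs $E^s_{\{x\}^j}$ with probability $\frac12+g_{x,j}(\sigma)/(2a_j)$ and otherwise does nothing. Then
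$$\mu^sG=\big(1-g_{x,j}/(2a_j)\big)\mu^s .$$
By (7), the process started from the uniform measure $\mu^0$ has law $\mu^s$ at time $s$.

Realize each ring by an independent random local map. Let $\omega_x$ consist of the initial spin at $x$ and all rings centred at $x$, together with their maps. The $\omega_x$ are independent, and the final configuration $\Psi(\omega)$ has law $\mu^1=\mu_N$.

*Step 2: recovering the noise.* The law of $\omega$ given $\Psi(\omega)=\sigma$ can be sampled by running backwards in time from $\sigma$, as follows.

- In state $\xi$ at time $s$, a ring of type $(x,j)$ occurs at rate $2a_j-g_{x,j}(\xi)\le3a_j$.
- The preceding state $\xi^-$ is drawn with probability proportional to $\mu^s(\xi^-)G(\xi^-,\xi)$.
- The map is drawn conditionally on taking $\xi^-$ to $\xi$.

To verify this, consider a trajectory with rings at times $s_i$ and successive states $\xi_0,\xi_1,\dots,\xi_p$. Its density under the backward process started from $\mu^1$ is
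$$\mu^1(\xi_p)\exp\Big(-\int_0^1\sum_{x,j}(2a_j-g_{x,j})\,ds\Big)\prod_{i=1}^p2a_{j_i}G_i(\xi_{i-1},\xi_i)\frac{\mu^{s_i}(\xi_{i-1})}{\mu^{s_i}(\xi_i)},$$
where the integrand is evaluated along the trajectory. By (7), this equals the forward density
$$\mu^0(\xi_0)\,e^{-\sum_{x,j}2a_j}\prod_{i=1}^p2a_{j_i}G_i(\xi_{i-1},\xi_i).$$

Each backward step reads only $\{x\}^{j+r}$. We generate the backward rings by thinning Poisson clocks of rates $3a_j$ that do not depend on $\sigma$.

*Step 3: resampling the noise.* Let $Q$ be a cube of side $5\kappa k$. Define a kernel $K_1$ as follows. Given $\sigma$, sample $\omega$ as in Step 2, replace $(\omega_x)_{x\in Q^k}$ by a fresh independent copy, and apply $\Psi$. This kernel is reversible for $\mu_N$, because resampling coordinates is reversible for the law of $\omega$.

All rings used belong to a Poisson process with rates $5a_j$ that does not depend on $\sigma$. A *chain* is a time-ordered sequence of its rings in which consecutive sets $\{x\}^{j+r}$ intersect. Let $\mathcal G$ be the event that every chain satisfies $\sum_i2(j_i+r)\le k$. For small $\theta>0$,
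$$M_\theta=\sum_j5a_j(2j+2r+1)^{2d}e^{2\theta(j+r)}<\infty .$$
The expected sum of $e^{\theta\sum_i2(j_i+r)}$ over chains of length $p$ is at most $N^dM_\theta^p/p!$. Hence
$$\mathbb P(\mathcal G^c)\le N^de^{M_\theta-\theta k}\le\varepsilon_0$$
for large $k$.

Fix all the auxiliary randomness, and suppose that $\mathcal G$ holds. Dependence passes only along chains. So the recovered $\omega_x$ depends only on $\sigma$ in $\{x\}^k$, and the value of $\Psi$ at $y$ depends only on the noise in $\{y\}^k$. Consequently:

- the output equals $\sigma$ off $Q^{2k}$;
- the output on $Q$ does not depend on $\sigma$;
- the output at $y$ depends only on $\sigma$ in $\{y\}^{2k}$.

*Step 4: making a gate.* Let $K_2$ be $K_1$ with every move that changes a spin off $Q^{2k}$ rejected. It is still reversible.

Put $U=Q^{5k}$, and define $K$ as follows. Read $\sigma_U$, and extend it by an auxiliary sample from $\mu_N(\cdot\mid\sigma_U)$. Apply $K_2$ to this extension, and copy the resulting spins in $Q^{2k}$ into $\sigma$.

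As a kernel on $S^U$, $K$ is reversible for the marginal of $\mu_N$. It changes only $Q^{2k}$, and $Q^{2k+r}\subset U$. Therefore $E_{Q^{2k}}K=E_{Q^{2k}}$, and $K$ is a gate on $U$.

On $\mathcal G$ there is no rejection, and the auxiliary extension has no effect on the output. Running two inputs with the same randomness in $K_1$, the three properties above show that $K$ is a $(Q,5k,\varepsilon_0)$-eraser. ∎

## 6. Cutoff

**Proposition 9.** Inequality (4) implies (e).

We use Salez's varentropy method [20]. Locality and (4) take the place of his curvature assumption. Throughout, $N$ is large and $k=\lceil\log^2N\rceil$.

*Proof. Upper bound.* By (1) and (2),
$$D(\nu P_t)\le e^{-ct}D(\nu). \tag{8}$$
Since $D(\delta_\eta)\le CN^d$, Pinsker's inequality gives $t_N(\varepsilon)=O_\varepsilon(\log N)$.

*Lower bound.* Let $\phi$ be the indicator that $\sigma_0$ takes a fixed value. Its Dirichlet form is at most its variance. Jensen's inequality for the spectral measure then gives $\operatorname{Cov}_\mu(\phi,P_t\phi)\ge e^{-t}\operatorname{Var}_\mu\phi$. So at $t=\frac14\log N$ there are $\eta,\eta'$ with
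$$P_t\phi(\eta)-P_t\phi(\eta')\ge cN^{-1/4}.$$

Choose $p=\lfloor N/(2k+1)\rfloor$ disjoint translates of $\{0\}^k$. Form one initial condition by copying $\eta|_{\{0\}^k}$ into each of them, and another by copying $\eta'|_{\{0\}^k}$.

In each cube, multiply the translate of $\phi$ at time $t$ by the indicator that the history of the centre stays in the cube. These variables are independent. By (3), all the indicators equal one except with probability smaller than any power of $N$.

The averages of these variables under the two initial conditions have means differing by order $N^{-1/4}$ or more, and variances at most $1/p=o(N^{-1/2})$. By Chebyshev's inequality, the two laws are at distance $1-o(1)$. Thus $t_N\ge\frac14\log N$.

*Varentropy.* Let $0<t=O(\log N)$, $\nu=\delta_\eta P_t=f\mu$ and $H(t)=D(\nu)$. We claim that
$$\operatorname{Var}_\nu(\log f)\le1+Ck^{2d}|H'(t)|. \tag{9}$$

The configuration $X$ at time $t$ is a function of the independent update sequences at the sites. Let $X^x$ be obtained by resampling the sequence at $x$. The Efron–Stein inequality gives
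$$\operatorname{Var}_\nu(\log f)\le\tfrac12\sum_x\mathbb E\big(\log f(X)-\log f(X^x)\big)^2 .$$
By (3), $X$ and $X^x$ agree off $B=\{x\}^k$ except with probability at most $N^de^{-k/v}$. Since $f\le e^{CN^d}$, we have $\nu(\log^4f)\le CN^{4d}$. By Cauchy–Schwarz, the exceptional events contribute $o(1)$ in total.

Put $u=f/E_Bf$, so that $u\le e^{Ck^d}$. When $X$ and $X^x$ agree off $B$, the function $E_Bf$ takes the same value at both. Both have law $\nu$, so the remaining contribution of $x$ is at most
$$2\nu(\log^2u)=2(\nu E_B)(u\log^2u)\le Ck^d\,(\nu E_B)(u\log u-u+1)=Ck^dD_B(\nu).$$
Here we used the elementary bound $u\log^2u\le C(1+\log_+u)(u\log u-u+1)$. Summing over $x$ and applying (4) and (2) proves (9).

*The window.* Let $t_0=t_N(1-\varepsilon)$ and $t\in(t_0,t_0+1]$. Then $\mu[\min(f,1)]\ge\varepsilon$ and $\mu(f>2/\varepsilon)\le\varepsilon/2$. Hence $\nu(f\le2/\varepsilon)\ge\varepsilon/2$. Since $\nu(\log f)=H(t)$, Chebyshev's inequality and (9) give
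$$\big(H(t)-\log(2/\varepsilon)\big)_+^2\le\frac2\varepsilon\big(1+Ck^{2d}|H'(t)|\big).$$

As long as $H$ exceeds a large constant depending on $\varepsilon$, it follows that $(1/H)'\ge c_\varepsilon k^{-2d}$. Since $H$ is nonincreasing, $H(t_0+1)\le C_\varepsilon k^{2d}$, uniformly in $\eta$. By (8) and Pinsker's inequality, the distance to equilibrium is at most $\varepsilon$ after a further time $O_\varepsilon(\log k)=O_\varepsilon(\log\log N)$. ∎

## 7. Proofs of Theorems 1 and 2 and Corollary 3

### Proof of Theorem 1

*(a)⇒(E).* Choose $j$ with $2^{-j}\le\delta_0$. At time $jt_N$, the distance to equilibrium is at most $\delta_0$. Put $k=\lfloor N/(12\kappa)\rfloor$ and $c_0=1/(24\kappa jv)$, and choose $N_0$ so that $k\ge k_0$. Then $jt_N\le k/v$, and Proposition 7 applies.

*(b)⇒(E).* Apply Proposition 7 with $t=k/v$ and $k$ large.

*(E)⇒(d) and (e).* These follow from Propositions 5 and 9.

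*(e)⇒(a).* This is immediate.

*(d)⇒(c).* A subsequential local limit of the measures $\mu_N$ is a Gibbs measure, and the LSI for each local function passes to the limit.

*(c)⇒(b).* We recall the argument, since we need its uniformity; compare [3]. An LSI gives $D(\nu P_t\|\mu)\le e^{-ct}D(\nu\|\mu)$. Put $k=\lceil vt\rceil$, and let $\nu$ be $\mu$ conditioned to agree with $\eta$ on $\Lambda^k$. Then $D(\nu\|\mu)\le C|\Lambda^k|$. By (3) and Pinsker's inequality,
$$\|\delta_\eta P_t-\mu\|_\Lambda\le|\Lambda|e^{-t}+\big(C|\Lambda|(2k+1)^de^{-ct}\big)^{1/2}.$$
This gives (b). ∎

### Proof of Theorem 2

*(i).* Run the $V$-dynamics on a large torus. A single disagreement is removed at rate $|V|$, and creates new disagreements at expected rate at most $(1-\delta)|V|$. By path coupling, the distance to equilibrium is at most $N^de^{-\delta|V|t}$. Proposition 7 applies with $N=12\kappa k$, $t=k/v$ and $k$ large.

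*(ii).* Martinelli and Olivieri [4, Part I] proved that, for attractive finite-range systems with spins $\pm1$, weak mixing implies $\|P_tf-\mu(f)\|_\infty\le C_fe^{-ct}$ for local $f$. Their form of weak mixing follows from (WM) by monotone coupling. Apply their result to $f=\sigma_0$. The monotone coupling of the dynamics and a union bound over $\Lambda$ then give (b).

*(iii).* This is Proposition 8.

*The converse.* Suppose that $h$ is regular, and choose $N\ge N_0$ with $t_N(1/8)\le c_0N$. By continuity on this fixed torus, (a) holds with the same $N$ in a neighbourhood of $h$. By Propositions 7 and 5 and the proof of (c)⇒(b), the constants in (b) are uniform in a bounded such neighbourhood. They are therefore uniform on compact sets of regular interactions.

The measure $E_{\{0\}^k}(\eta,\cdot)$ is invariant under Glauber dynamics restricted to $\{0\}^k$. Run this dynamics for time $(k-r)/v$. By (3) and (b), its marginal on $\{0,\dots,r\}^d$ is within $Ce^{-ck}$ of that of $\mu$. This gives (WM). ∎

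### Proof of Corollary 3

Part 1 is the equivalence of (a) and (e). Part 2 was shown in the proof of the converse above.

For part 3, use the path obtained by varying the inverse temperature over $[0,\beta]$. By the Edwards–Sokal coupling, the left side of (WM) is at most twice the wired random-cluster probability that $\{0,\dots,r\}^d$ is connected to the boundary; see [21]. This probability increases with the inverse temperature. At any $\beta<\beta_c$ it decays exponentially in $k$, by Duminil-Copin, Raoufi and Tassion [22, Theorem 1.2]. So Theorem 2(iii) applies.

For part 4, Ott [23] proved exponential weak mixing for the ferromagnetic Ising model in any nonzero field. So Theorem 2(ii) applies. ∎

## 8. Proof of Theorem 4

We decouple cubes by a Gaussian observation, in the spirit of [24]. The transport inequality shows that this observation carries little entropy.

It suffices to treat $\nu=f\mu$ with $f$ smooth and bounded above and below by positive constants. Put $\mathcal I=\int|\nabla\log f|^2d\nu$ and $\tau=\sum_zJ(z)\min(1,|z|_1/L)$.

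Partition $\mathbb Z^d$ into cubes of side $L$, with a uniformly random shift. Define $\Gamma\succeq0$ by
$$\langle x,\Gamma x\rangle=\sum_{\{i,j\}\subset\Lambda\text{ in different cubes}}|B_{ij}|\big(x_i-\operatorname{sgn}(B_{ij})x_j\big)^2 .$$
Then $B+\Gamma$ has no entries between different cubes. Sites $i$ and $j$ lie in different cubes with probability at most $\min(1,|i-j|_1/L)$. Hence $\mathbb E\Gamma\preceq2\tau I$.

Fix the partition, and observe $Z=\Gamma^{1/2}X+\zeta$, where $X$ has law $\nu$ or $\mu$ and $\zeta$ is an independent standard Gaussian vector. The chain rule gives
$$D(\nu\|\mu)=D(\nu_Z\|\mu_Z)+\int D\big(\nu(\cdot\mid z)\,\|\,\mu(\cdot\mid z)\big)\,\nu_Z(dz). \tag{10}$$

The conditional law $\mu(\cdot\mid z)$ is proportional to
$$\exp\big(-\tfrac12\langle x,\Gamma x\rangle+\langle\Gamma^{1/2}z,x\rangle\big)\,\mu(dx),$$
so it is a product over the cubes. Since $\lambda I+B+\Gamma\succeq\gamma I$, the potential of each factor is the sum of a $\gamma$-uniformly convex function and a function of oscillation at most $ML^d$.

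Apply the Bakry–Émery criterion, the Holley–Stroock lemma and tensorization. The density of $\nu(\cdot\mid z)$ with respect to $\mu(\cdot\mid z)$ is a constant multiple of $f$. So the last term of (10) is at most $e^{ML^d}\mathcal I/(2\gamma)$.

Let $(X,Y)$ be an optimal coupling of $\nu$ and $\mu$, which does not depend on the partition. Joint convexity of relative entropy gives
$$D(\nu_Z\|\mu_Z)\le\tfrac12\mathbb E\langle X-Y,\Gamma(X-Y)\rangle .$$
Averaged over the partition, the right side is at most
$$\tau W_2(\nu,\mu)^2\le\frac{2\tau}\rho D(\nu\|\mu)\le\tfrac12D(\nu\|\mu).$$
Averaging (10) and absorbing this term proves the theorem. ∎

## 9. What remains open

We have not shown that (WM) at a single interaction implies regularity in general. Theorem 2 proves this for attractive systems and for systems joined to infinite temperature by a uniformly weakly mixing path. By Proposition 5, the general case reduces to constructing one eraser.

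We do not identify the location of the cutoff. In Theorem 4, the constant depends on $J$, $M$ and $\gamma$ as well as on the transport constant, so the finer dependence asked for in [1, Remark 1] is not obtained.

## References

1. K. Marton, Measure concentration for Euclidean distance in the case of dependent random variables, *Ann. Probab.* 32 (2004); correction, 38 (2010).
2. D. Stroock, B. Zegarlinski, The logarithmic Sobolev inequality for discrete spin systems on a lattice, *Comm. Math. Phys.* 149 (1992).
3. D. Stroock, B. Zegarlinski, On the ergodic properties of Glauber dynamics, *J. Stat. Phys.* 81 (1995).
4. F. Martinelli, E. Olivieri, Approach to equilibrium of Glauber dynamics in the one phase region, I and II, *Comm. Math. Phys.* 161 (1994).
5. F. Cesi, Quasi-factorization of the entropy and logarithmic Sobolev inequalities for Gibbs random fields, *Probab. Theory Related Fields* 120 (2001).
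6. K. Marton, Logarithmic Sobolev inequalities in discrete product spaces: a proof by a transportation cost distance, arXiv:1507.02803.
7. P. Caputo, D. Parisi, Block factorization of the relative entropy via spatial mixing, arXiv:2004.10574.
8. A. Blanca, P. Caputo, Z. Chen, D. Parisi, D. Štefankovič, E. Vigoda, On mixing of Markov chains: coupling, spectral independence, and entropy factorization, *Electron. J. Probab.* 27 (2022).
9. F. Münch, Ollivier curvature, isoperimetry, concentration, and log-Sobolev inequality, preprint (2023).
10. M. Aizenman, R. Holley, Rapid convergence to equilibrium of stochastic Ising models in the Dobrushin Shlosman regime, *IMA Vol. Math. Appl.* 8 (1987).
11. A. Blanca, R. Gheissari, H. Park, X. Zhang, Rapid mixing of Potts Glauber dynamics throughout uniqueness, arXiv:2610.42059.
12. C. Yin, V. Khemani, Fast mixing and thermal phases from strong decay of correlations, arXiv:2611.17433.
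13. H. Chen, Z. Ding, J. Lu, Size-independent logarithmic Sobolev inequalities for quantum Gibbs samplers, arXiv:2610.31571.
14. E. Lubetzky, A. Sly, Cutoff for the Ising model on the lattice, *Invent. Math.* 191 (2013); Cutoff for general spin systems with arbitrary boundary conditions, *Comm. Pure Appl. Math.* 67 (2014); Information percolation and cutoff for the stochastic Ising model, *J. Amer. Math. Soc.* 29 (2016).
15. A. Sly, S. Yang, Information percolation and cutoff for Potts Glauber dynamics, arXiv:2608.26259.
16. F. Otto, C. Villani, Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality, *J. Funct. Anal.* 173 (2000).
17. P. Cattiaux, A. Guillin, On quadratic transportation cost inequalities, *J. Math. Pures Appl.* 86 (2006).
18. F. Otto, M. Reznikoff, A new criterion for the logarithmic Sobolev inequality and two applications, *J. Funct. Anal.* 243 (2007); K. Marton, An inequality for relative entropy and logarithmic Sobolev inequalities in Euclidean spaces, arXiv:1206.4868.
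19. J. Cohen, Y. Iwasa, G. Rautu, M. Ruskai, E. Seneta, G. Zbaganu, Relative entropy under mappings by stochastic matrices, *Linear Algebra Appl.* 179 (1993).
20. J. Salez, Cutoff for non-negatively curved Markov chains, *J. Eur. Math. Soc.* 26 (2024); Cutoff for non-negatively curved diffusion processes, preprint (2025).
21. Y. Spinka, Finitary codings for spatial mixing Markov random fields, arXiv:1803.10578.
22. H. Duminil-Copin, A. Raoufi, V. Tassion, Sharp phase transition for the random-cluster and Potts models via decision trees, *Ann. of Math.* 189 (2019).
23. S. Ott, Weak mixing and analyticity of the pressure in the Ising model, *Comm. Math. Phys.* 377 (2020).
24. R. Bauerschmidt, T. Bodineau, A very simple proof of the LSI for high temperature spin systems, *J. Funct. Anal.* 276 (2019).
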